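\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathfrak A}
\newcommand{\bB}{\mathfrak B}
\newcommand{\bC}{\mathfrak C}
\newcommand{\bD}{\mathfrak D}
\newcommand{\bF}{\mathfrak F}
\newcommand{\bM}{\mathfrak M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Age}{Age}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Opt}{Opt}
\DeclareMathOperator{\Feas}{Feas}
\DeclareMathOperator{\OIT}{OIT}
\DeclareMathOperator{\LP}{LP}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
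\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{A Dichotomy for Resilience Problems and for\\
Finite-Valued Constraint Satisfaction over Infinite Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The resilience problem of a query asks how many tuples must be deleted from a
database to make the query false. We prove that under bag semantics this problem
is in P or NP-complete for every union of conjunctive queries and every choice of
exogenous relations, and that the applicable case can be computed from the query.
Our proof confirms the resilience tractability conjecture of Bodirsky,
Semani\v{s}inov\'a, and Lutz and shows that linear programming solves all tractable
cases. The method applies to valued constraint satisfaction problems (VCSPs) more
generally. We show that the VCSP of every finite-valued structure with an
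oligomorphic automorphism group is NP-hard or solved by a linear programming
relaxation. This extends the dichotomy of Thapper and \v{Z}ivn\'y to infinite
domains, without any assumption of finite boundedness. As a consequence, without
exogenous relations, resilience is in P or NP-hard for every homomorphism-closed
query in guarded second-order logic.
\end{abstract}

\section{Introduction}

A database that satisfies a query $\mu$ can usually be made to violate it by
deleting tuples. The least number of deletions needed is the \emph{resilience} of
the database~\cite{FGIM15}. Under \emph{bag semantics}, which we adopt throughout,
tuples have multiplicities and every copy has to be deleted separately. Some
relations may be declared \emph{exogenous}, in which case their tuples cannot be
deleted. Computing resilience is easy for some conjunctive queries and NP-hard for
others, and it has been conjectured that nothing in between occurs~\cite{MG}.

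Bodirsky, Semani\v{s}inov\'a, and Lutz~\cite{BSL} translated these problems into
\emph{valued constraint satisfaction problems (VCSPs)} over countable structures
with an oligomorphic automorphism group. For unions of incidence-acyclic queries
the domain can be taken to be finite, and they obtained a dichotomy in this case.
For arbitrary unions of connected queries they gave one sufficient condition for
hardness, a pp-construction of 1-in-3-SAT, and one for tractability, a canonical
pseudo cyclic fractional polymorphism. Their \emph{resilience tractability
conjecture} says that one of the two conditions always applies.

In this article we prove this conjecture, including exogenous relations
(Theorem~\ref{thm:main}). It follows that the resilience problem of every union of
conjunctive queries is in P or NP-complete, and we show how to compute which is
the case (Theorem~\ref{thm:ucq}). The tractable problems are solved by an explicit
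linear program, so the algorithms behind the finite-domain CSP dichotomy are not
needed to solve them.

Our second result concerns \emph{finite-valued} structures, in which no cost is
infinite. If such a structure has an oligomorphic automorphism group, then it
pp-constructs 1-in-3-SAT or a linear programming relaxation solves its VCSP
(Theorem~\ref{thm:fv}). This proves the finite-valued case of the general VCSP
conjecture in~\cite[Section~9]{BSL}, and it does so without the hypothesis made
there that the automorphism group comes from a reduct of a finitely bounded
homogeneous structure. We deduce a dichotomy for the resilience of all
homomorphism-closed queries in guarded second-order logic, without exogenous
relations (Corollary~\ref{cor:gso}). This covers conjunctive two-way regular path
queries and monadic Datalog.

Both results come from one rounding theorem. The optimal solutions of an instance
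are organised into \emph{atoms}, which behave like the vertices of a polyhedron.
If 1-in-3-SAT has no pp-construction, then the edges of all these polyhedra can be
oriented consistently. This lets us choose a vertex in every bounded face in a way
that commutes with projections. An averaging argument moves any solution of the
linear program onto bounded faces, where the chosen vertices round it without loss.

\paragraph{Related Work.}
Freire, Gatterbauer, Immerman, and Meliou classified self-join-free conjunctive
queries under set semantics~\cite{FGIM15} and later treated some queries with
self-joins~\cite{FGIM20}. Makhija and Gatterbauer~\cite{MG} classified
self-join-free queries under bag semantics. They also proposed linear programming
as a uniform algorithm; our relaxation is larger than theirs, and we make no claim
about theirs. Regular path queries are studied in~\cite{AGMM,BSL}. The closest
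result after~\cite{BSL} is due to Bodirsky and Semani\v{s}inov\'a~\cite{BS}, who
proved the dichotomy and a variant of the conjecture for signatures that consist
of one binary relation. To our knowledge the general case was open.

For finite domains, Theorem~\ref{thm:fv} is the dichotomy of Thapper and
\v{Z}ivn\'y~\cite{TZ}; see~\cite{KTZ,TZ17} for the power of linear programming in
that setting. Over infinite domains, classifications were known for particular
classes, such as the temporal VCSPs~\cite{BBS}. Several of our tools have
precedents. The swaps of Section~\ref{sec:hard} generalise the Max-Cut condition
of~\cite{TZ}, and the use of metric intervals there is in the spirit
of~\cite{Kar}. Graphs on oriented pairs of domain elements, which our links
generalise, appear in~\cite{KZ,TZ}. The construction in Lemma~\ref{lem:share} is
modelled on the valuation functions of~\cite{HKN}.

\paragraph{Outline.}
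We proceed from arbitrary valued structures to resilience. After the preliminaries
in Section~\ref{sec:prelim}, Section~\ref{sec:atoms} introduces atoms and faces.
Section~\ref{sec:hard} contains the hardness proof, Section~\ref{sec:orient} the
orientation of edges, and Section~\ref{sec:round} the rounding theorem. We apply
it to finite-valued structures in Section~\ref{sec:fv} and to resilience in
Section~\ref{sec:res}. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. Tuples are indexed by finite sets of variables. For
$a\in B^V$ and an injection $\iota\colon S\to V$, the \emph{restriction}
$a|\iota$ is $a\circ\iota$; for an inclusion we write $a|S$. Relations and sets of
relations are restricted elementwise, and the restriction of a probability
distribution is its image. All distributions have finite support. The expectation
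of $f$ under $p$ is written $p(f)$, with $0\cdot\infty=0$, and $\delta_x$ is the
point mass at $x$.

\subsection{Valued Structures}

A \emph{valued structure} $\Gamma$ has a countable domain $B$, a finite signature
$\tau$, and a function $R\colon B^n\to\Q\cup\{\infty\}$ for each $n$-ary
$R\in\tau$. It is \emph{finite-valued} if the value $\infty$ does not occur. We
identify a relation with the function that is $0$ on it and $\infty$ elsewhere.
The relation $\Feas(f)$ consists of the tuples where $f$ is finite, and $\Opt(f)$
of those among them where $f$ is minimal.

An \emph{instance} of $\VCSP(\Gamma)$ is a sum $\phi$ of expressions
$R(x_1,\dots,x_n)$ with $R\in\tau$, and its \emph{cost} is its minimum over all
assignments. The problem is to decide whether the cost is at most a given
threshold. (Equality constraints, which~\cite{BSL} allows as well, can be removed
by identifying variables.)

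\emph{Throughout, $\Aut(\Gamma)$ is oligomorphic}: for every $n$ it has finitely
many orbits on $B^n$. So there are finitely many invariant relations of each
arity, and invariant functions take finitely many values. In particular, all
minima below exist.

\subsection{Known Conditions for Hardness and Tractability}

Let $\langle\Gamma\rangle$ be the closure of equality and the functions of
$\Gamma$ under substitution of variables, sums, minimisation over variables,
non-negative rational scaling, rational shifts, $\Feas$, and $\Opt$. Let
$\OIT=\{(1,0,0),(0,1,0),(0,0,1)\}$. We say that $\Gamma$ \emph{pp-constructs
$\OIT$} if $(\{0,1\};\OIT)$ has a pp-construction in $\Gamma$ in the sense
of~\cite[Section~5]{BSL}. We need only two facts from there. First, this holds if
some $3d$-ary relation in $\langle\Gamma\rangle$, read as a ternary relation on
$B^d$, gives a structure homomorphically equivalent to $(\{0,1\};\OIT)$. Second,
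it implies that $\VCSP(\Gamma)$ is NP-hard.

A distribution $\omega$ on operations $f\colon B^\ell\to B$ is a \emph{fractional
polymorphism} of $\Gamma$ if
\[
\mathbb E_{f\sim\omega}\,R\bigl(f(a^1,\dots,a^\ell)\bigr)\le
\frac1\ell\sum_{j=1}^\ell R(a^j)
\]
for all $R\in\tau$ and all tuples $a^j$, where $f$ acts componentwise.

The \emph{age} of a relational structure $\bC$ is the class of finite structures
that embed into it. The structure is \emph{homogeneous} if isomorphisms between
finite substructures extend to automorphisms. It is \emph{finitely bounded} if
its signature is finite and its age is defined by a universal sentence. Let $\bC$
have both properties. An operation $f$ is \emph{canonical} with respect to
$\Aut(\bC)$ if the orbit of $f(a^1,\dots,a^\ell)$ depends only on the orbits of
the tuples $a^j$. It is \emph{pseudo cyclic} if
$e_1f(x_1,\dots,x_\ell)=e_2f(x_2,\dots,x_\ell,x_1)$ for some $e_1,e_2$ in the
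pointwise closure of $\Aut(\bC)$. A canonical $f$ is pseudo cyclic if
$f(a^1,\dots,a^\ell)$ and $f(a^2,\dots,a^\ell,a^1)$ always lie in the same orbit
(\cite{BPP}; see~\cite[Section~7]{BSL}). A fractional polymorphism has one of
these properties if all operations in its support do.

\begin{theorem}[{\cite[Section~7]{BSL}}]\label{thm:bsl}
Let $\bC$ be finitely bounded and homogeneous with
$\Aut(\bC)\subseteq\Aut(\Gamma)$. If $\Gamma$ has a fractional polymorphism of
arity at least $2$ that is canonical and pseudo cyclic with respect to
$\Aut(\bC)$, then $\VCSP(\Gamma)$ is in P.
\end{theorem}

\section{Atoms and Faces}\label{sec:atoms}

For a finite set $V$, let $\cE(V)$ consist of the functions on $B^V$ of the form
\[
a\mapsto c+\min_{b\in B^W}\sum_i g_i(a,b),
\]
where $c\in\Q$, the set $W$ is finite, and each $g_i$ is $\Feas(R)$ or a positive
rational multiple of $R$, for some $R\in\tau$, applied to variables from $V$ and
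$W$. These functions lie in $\langle\Gamma\rangle$. They are closed under
substitution of variables, sums, positive scaling, shifts, minimisation, and
$\Feas$.

\begin{definition}
A \emph{frame} on $V$ is a non-empty relation $\Phi=\Feas(f)$ with $f\in\cE(V)$.
Let $\cE(\Phi)$ be the set of restrictions to $\Phi$ of those functions in
$\cE(V)$ that are finite on $\Phi$. A relation is \emph{optimal} in $\Phi$ if it
is the set of minimisers of a function in $\cE(\Phi)$. If this function has
minimum $0$, it is a \emph{penalty} for the relation. An \emph{atom} of $\Phi$ is
an inclusion-minimal optimal relation, and $K(\Phi)$ is the finite set of atoms.
\end{definition}

Restrictions, preimages under restriction, and non-empty intersections of frames
are frames. If $\Gamma$ is finite-valued, the only frame on $V$ is $B^V$. Other
frames are needed only for exogenous relations.

\begin{lemma}\label{lem:basic}
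Let $\Phi$ be a frame on $V$, let $\iota\colon S\to V$ be injective, and let
$\Psi=\Phi|\iota$. Let $R$ be optimal in $\Phi$ and let $f\in\cE(\Phi)$.
\begin{enumerate}
\item The minimisers of $f$ on $R$ form an optimal relation. Hence non-empty
intersections of optimal relations are optimal, $f$ is constant on each atom, and
an atom that meets $R$ is contained in $R$.
\item $R|\iota$ is optimal in $\Psi$, and the function
$x\mapsto\min\{f(a): a\in R,\ a|\iota=x\}$ on $R|\iota$ extends to a function in
$\cE(\Psi)$. The preimage in $\Phi$ of an optimal relation of $\Psi$ is optimal.
\item The atoms contained in $R|\iota$ are precisely the restrictions of the atoms
contained in $R$. On such an atom $X$, the function in (2) equals the least value
of $f$ on an atom $Z\subseteq R$ with $Z|\iota=X$.
\item Let $\Phi_1,\Phi_2$ be frames on $V_1,V_2$ that agree on $V_1\cap V_2$.
Their conjunction is a frame on $V_1\cup V_2$ that restricts to $\Phi_1$ and
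$\Phi_2$. Atoms of $\Phi_1$ and $\Phi_2$ that agree on $V_1\cap V_2$ are
restrictions of a common atom of this frame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a penalty for $R$ and let $M$ be a large integer. For (1), minimise
$f+Mg$. For (2), minimise $g$, respectively $f+Mg$, over the fibres of
$\Phi\to\Psi$; for preimages, pull back a penalty.

For (3), let $Z$ be an atom. The optimal relation $Z|\iota$ contains an atom $X$.
The preimage of $X$ meets $Z$ and hence contains it, so $Z|\iota=X$. Conversely,
let $X\subseteq R|\iota$ be an atom. The minimisers of $f$ on the preimage of $X$
in $R$ form an optimal relation, which contains an atom $Z$, and $Z|\iota=X$.
This also gives the second claim, since the function in (2) is constant on $X$.

The first claim of (4) is clear. The preimages of the two atoms intersect, and any
atom in the intersection is as required.
\end{proof}

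A \emph{face} of $\Phi$ is the set of atoms contained in an optimal relation, that
is, the set of minimisers in $K(\Phi)$ of a function in $\cE(\Phi)$. By (3), items
(1) and (2) also hold for faces, and we use this without comment. An \emph{edge}
is a face with two elements. Every rational function on an edge is the restriction
of a function in $\cE(\Phi)$, as one sees by combining constants with penalties
for its two atoms.

\begin{example}\label{ex:oriented}
Let $\Gamma$ be the generic oriented graph, where $R(x,y)$ costs $0$ on arcs and
$1$ elsewhere. Its VCSP is the resilience problem for
$\exists x,y\,(R(x,y)\wedge R(y,x))$. Every assignment can be replaced by an
embedding of a tournament without increasing the cost. So there are two atoms on
$\{x,y\}$, one for each direction of the arc. They form an edge, which is reversed
when $x$ and $y$ are exchanged.
\end{example}

\begin{lemma}[descent]\label{lem:descent}
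Let $F$ be a face, let $f\in\cE(\Phi)$, and suppose that $X\in F$ does not
minimise $f$ on $F$. Then there is an edge $\{X,Y\}\subseteq F$ with $f(Y)<f(X)$.
\end{lemma}

\begin{proof}
Let $G\subseteq F$ be a minimal face that contains $X$ and an atom with a smaller
value of $f$. Let $g$ be a penalty for $X$. Suppose that $X$ does not minimise
$f'\in\cE(\Phi)$ on $G$, and put
\[
t=\max_{Y\in G\setminus\{X\}}\frac{f'(X)-f'(Y)}{g(Y)}>0 .
\]
The minimisers of $f'+tg$ on $G$ are $X$ and at least one other atom, and these
other atoms have smaller $f'$ than $X$. For $f'=f$, minimality shows that all of
$G\setminus\{X\}$ has smaller $f$ than $X$. So no proper subface of $G$ contains
$X$ and another atom. Now let $f'$ be a penalty for some $Y\in G\setminus\{X\}$.
Then $f'+tg$ is constant on $G$, so $Y$ is the unique maximiser of $g$ on $G$.
Hence $Y$ is unique.
\end{proof}

We turn to distributions on a frame $\Phi$. A distribution on atoms or on orbits
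is regarded as a distribution on tuples by choosing one tuple in each. Write
$q\preceq p$ if $q(f)\le p(f)$ for all $f\in\cE(\Phi)$, and $q\equiv p$ if
equality always holds. Fix $f_1,\dots,f_d\in\cE(\Phi)$ whose linear span contains
$\cE(\Phi)$, and let $h_\Phi$ be their sum. Then $q\preceq p$ and
$q(h_\Phi)=p(h_\Phi)$ imply $q\equiv p$.

\begin{definition}
A distribution $p$ is \emph{reduced} if $q\preceq p$ implies $q\equiv p$. A face
$F$ is \emph{flat} if for every $f\in\cE(\Phi)$ some function in $\cE(\Phi)$
equals $-f$ on $F$.
\end{definition}

Subfaces of flat faces are flat. So are their restrictions: pull $f$ back, negate
it on $F$, and apply Lemma~\ref{lem:basic}(2). Whether $p$ is reduced depends
only on its support. Indeed, if $q$ is strictly below $p$ and $p'$ has the same
support as $p$, then $p'+\eta(q-p)$ is strictly below $p'$ for small $\eta>0$.

\begin{lemma}\label{lem:reduced}
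\leavevmode
\begin{enumerate}
\item For every distribution $p$ on $\Phi$ there is a reduced distribution
$q\preceq p$ on atoms.
\item Every distribution whose support is contained in a flat face is reduced.
\item If $p$ is reduced, there is a unique face $F(p)$ that is the support of a
distribution equivalent to $p$, and it is flat. Moreover, $p|\iota$ is reduced in
$\Phi|\iota$, and $F(p|\iota)=F(p)|\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that no distribution $q$ on atoms satisfies $q\preceq p$. By
compactness and the minimax theorem, some rational convex combination $f$ of
functions in $\cE(\Phi)$ exceeds $p(f)$ on all atoms. This is impossible, since
$f$ attains its minimum on an atom. Among the distributions $q\preceq p$ on atoms,
choose one that minimises $q(h_\Phi)$. If $q'\preceq q$, take $q''\preceq q'$ on
atoms. Then $q''\equiv q$, and so $q'\equiv q$.

(2) Let $p$ be supported in a flat face $F$ and let $q\preceq p$. Take
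$q'\preceq q$ on atoms. A penalty for $F$ shows that $q'$ is supported in $F$.
Flatness then gives $q'\equiv p$, so $q\equiv p$.

(3) By (1) we may assume that $p$ is a distribution on atoms. View $\cE(\Phi)$ as
a set of functions on $K(\Phi)$. Let $L$ be its real span and $H$ the real convex
cone it generates, so that $H$ has non-empty interior in $L$. Every rational point
of $H$ lies in $\cE(\Phi)$. Put
\[
Q=\{f\in L: f(X)\ge p(f)\text{ for all }X\in K(\Phi)\}.
\]
This is the set of $f\in L$ that are minimal on the whole support of $p$, so it is
a rational polyhedral cone.

Suppose that $Q$ misses the interior of $H$. Then a non-zero linear form $\lambda$
on $L$ is non-negative on $Q$ and non-positive on $H$. By Farkas' lemma,
$\lambda(f)=\sum_X t_X(f(X)-p(f))$ with all $t_X\ge0$. For small $\eta>0$, the
distribution $p+\eta\sum_Xt_X(\delta_X-p)$ is strictly below $p$, a contradiction.
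So $Q$ contains a rational interior point $f$ of $H$. Its minimisers form a face
$F$ that contains the support of $p$. For $f'\in\cE(\Phi)$ and small rational
$\eta>0$ we have $f-\eta f'\in\cE(\Phi)$. Since $f$ is constant on $F$, the face
$F$ is flat.

Map each $X\in F$ to $(f_1(X),\dots,f_d(X))$ and take the convex hull. The point
$(p(f_1),\dots,p(f_d))$ lies in the relative interior of a face of this rational
polytope. By flatness, the atoms mapped into it form a face $F(p)\subseteq F$. The
point is a strictly positive convex combination of their images, which proves
existence. Equivalent distributions give the same value to each penalty, which
proves uniqueness. Finally, $p|\iota$ is equivalent to a distribution whose
support is the flat face $F(p)|\iota$.
\end{proof}

\section{Hardness from Swaps}\label{sec:hard}

Let $\Psi$ be a frame on a disjoint union $C\cup U$, and write its tuples as
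$(c,u)$. For $D\subseteq\Psi$ let
\[
D^{(n)}=\{(c,u_1,\dots,u_n): (c,u_i)\in D\text{ for all }i\}.
\]
Then $\Psi^{(n)}$ is a frame. We regard a subset of $\Psi^{(2)}$ as a binary
relation between the \emph{blocks} $u_1,u_2$ with parameter $c$. Such relations are
composed for each $c$ separately, and we often omit $c$.

Adding, permuting, or identifying blocks maps functions in $\cE(\Psi^{(n)})$ to
functions of the same kind. By Lemma~\ref{lem:basic}, a non-empty relation defined
from optimal relations by conjunction and existential quantification over blocks
is therefore optimal. Call a function on an optimal relation \emph{expressible} if
it extends to some $\cE(\Psi^{(n)})$. Minimising an expressible function over
blocks, subject to optimal relations, gives an expressible function.

\begin{definition}
A \emph{swap} is a face of some $\Psi^{(2)}$ whose atoms restrict on
$\bigl((c,u_1),(c,u_2)\bigr)$ to exactly the pairs $(X,Y)$ and $(Y,X)$, for
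distinct atoms $X,Y$ of $\Psi$.
\end{definition}

A swap need not relate every tuple of $X$ to every tuple of $Y$ with the same
parameter, so it does not directly give Max-Cut. We find a copy of Max-Cut in a
quotient instead.

\begin{theorem}\label{thm:swap}
If $\Gamma$ has a swap, then $\Gamma$ pp-constructs $\OIT$.
\end{theorem}

\begin{proof}
Let $R$ be an optimal relation whose atoms form the swap, and let $D$ be the
smallest optimal relation in $\Psi$ that contains $X\cup Y$. Both projections of
$R$ contain $D$ and contain no atoms other than $X$ and $Y$. So $X$ and $Y$ are
the only atoms in $D$. Replace $R$ by $R\cap D^{(2)}$. This keeps all atoms of
$R$, and both projections now equal $D$.

\medskip\noindent\emph{Step 1: an involution.}
Call an optimal relation contained in $D^{(2)}$ \emph{even} if the two
restrictions of each of its atoms are equal, and \emph{odd} if they are always
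different. By Lemma~\ref{lem:basic}(3), parities add under composition. The
relation $R$ is odd.

The transitive closure of a reflexive invariant relation is one of its powers. So
the transitive closure of $RR^{-1}$ is an even optimal relation that is an
equivalence relation on each fibre $D_c=\{u:(c,u)\in D\}$. Let $\theta$ be a
maximal relation with these properties. The relation
$\theta R^{-1}\theta R\theta$ is even, symmetric, and contains $\theta$, so its
transitive closure is $\theta$. Thus $R^{-1}\theta R\subseteq\theta$, and likewise
$R\theta R^{-1}\subseteq\theta$. Hence $R$ induces a permutation $\pi$ of the
$\theta$-classes in each fibre, and $\pi^j$ has the optimal graph
$P_j=\theta R^j$.

There are only finitely many relations $P_j$, so $\pi$ has a finite order $N$.
Since $P_N=\theta$ is even, $N$ is even. Let $\rho=\pi^{N/2}$. Suppose that $\rho$
fixes the class of a tuple in $X\cup Y$. The relation
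$\{(c,u):(c,u,u)\in P_{N/2}\}$ is then optimal and contains $X$ or $Y$. It is
closed under $R$ and $R^{-1}$, so it contains both and equals $D$. This
contradicts the choice of $N$. Hence $\rho$ moves every class that meets
$X\cup Y$.

\medskip\noindent\emph{Step 2: a metric.}
Let $g$ be a penalty for $\theta$, and define on $D^{(2)}$
\[
d_0(u,v)=\sum_{j=0}^{N-1}\min\{g(u',v')+g(v',u'): (u,u'),(v,v')\in P_j\}.
\]
This function is expressible and symmetric. It depends only on the classes of $u$
and $v$, is invariant under $\pi$, and vanishes exactly on $\theta$. Let $d$ be
the shortest-path distance for $d_0$ in each fibre. As $d_0$ has finitely many
values, a bounded number of steps suffices, so $d$ is expressible. It is a
$\pi$-invariant metric on the classes of each fibre.

The function $d(u,\rho v)$ is expressible by means of $P_{N/2}$. Hence
$d(u,\rho u)$ is constant on $X$ and on $Y$. The two values agree by
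$\pi$-invariance, and by Step~1 the common value $\Delta$ is positive.

\medskip\noindent\emph{Step 3: two classes.}
Consider the atoms contained in $D^{(2)}$ whose tuples $(c,a,b)$ satisfy
\begin{equation}\label{eq:geodesic}
d(a,b)>0\qquad\text{and}\qquad d(a,b)+d(b,\rho a)=\Delta .
\end{equation}
Every atom in $P_{N/2}$ is one of them. Choose such an atom $T$ for which
$\varepsilon=d(a,b)$ is least. Write $w=(c,a,b)$ and let
\[
Q=\{(w,u)\in D^{(3)}: w\in T,\ d(a,u)+d(u,b)=\varepsilon\}.
\]
By the triangle inequality $Q$ is optimal, and it contains $(w,a)$ and $(w,b)$ for
all $w\in T$. Say that $(w,u)\in Q$ has \emph{colour} $0$ if $u\mathrel\theta a$,
and colour $1$ if $u\mathrel\theta b$.

We claim that $(w,u)\in Q$ has a colour whenever it lies in an atom. Indeed,
\[
\Delta=d(a,\rho a)\le d(a,u)+d(u,\rho a)\le d(a,u)+d(u,b)+d(b,\rho a)=\Delta .
\]
So if $d(a,u)>0$, the atom containing $(c,a,u)$ satisfies~\eqref{eq:geodesic}. By
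the choice of $T$ we get $d(a,u)=\varepsilon$, and hence $d(u,b)=0$.

\medskip\noindent\emph{Step 4: the pp-construction.}
For $w\in T$ we have
\[
d(a,\rho a)=d(b,\rho b)=\Delta,\qquad d(a,\rho b)=d(b,\rho a)=\Delta-\varepsilon .
\]
On the optimal relation given by $(w,u_i)\in Q$ for $i\in[3]$, consider the
expressible function
\[
\sum_{i<j}d(u_i,\rho u_j)+\sum_i d(a,u_i).
\]
If all $(w,u_i)$ are coloured and exactly $0,1,2,3$ of them have colour $1$, its
value is $3\Delta$, $3\Delta-\varepsilon$, $3\Delta$, $3\Delta+3\varepsilon$,
respectively. The minimum is attained on an atom, so it is $3\Delta-\varepsilon$
by Step~3. Let $O$ be the optimal relation of minimisers. On the set of all tuples
$(w,u)$, define a ternary relation that holds for
$(w_1,u_1),(w_2,u_2),(w_3,u_3)$ if $w_1=w_2=w_3$ and $(w_1,u_1,u_2,u_3)\in O$. It
lies in $\langle\Gamma\rangle$. Call the resulting structure $\bM$.

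For any $w\in T$, the map $0\mapsto(w,a)$, $1\mapsto(w,b)$ is a homomorphism from
$(\{0,1\};\OIT)$ to $\bM$. For the other direction it suffices, by compactness, to
treat a finite connected substructure of $\bM$ with at least one tuple. Its
elements $(w,u_1),\dots,(w,u_n)$ share $w$. Regard the $u_i$ as blocks of
variables. The tuples of the substructure then give a conjunction of
$O$-constraints, which defines a non-empty and hence optimal relation in
$\Psi^{(n+2)}$. Take $(w',u_1',\dots,u_n')$ in an atom of this relation. Each
$(w',u_i')$ lies in an atom contained in $Q$, so it has a colour. By the values
listed above, these colours define a homomorphism to $(\{0,1\};\OIT)$.
\end{proof}

\section{Orienting the Edges}\label{sec:orient}

\begin{definition}
$\Gamma$ is \emph{mixing} if for every frame $\Psi$ on a disjoint union $C\cup U$
and every frame $\Theta\subseteq\Psi^{(2)}$ whose two projections equal $\Psi$,
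the relational power $\Theta^n$ equals $\Psi^{(2)}$ for all large $n$.
\end{definition}

Finite-valued structures are trivially mixing. The structures for resilience are
mixing by Lemma~\ref{lem:mixing} below. \emph{In this section and the next,
$\Gamma$ is mixing and does not pp-construct $\OIT$.}

Example~\ref{ex:oriented} shows that an orientation of edges cannot respect all
permutations of variables. The next definition records which symmetries have to
be respected.

\begin{definition}
A \emph{$k$-complex} $\cN$ assigns to each set $S$ with $|S|\le k$ a finite set of
\emph{nodes on $S$}. For each node $o$ on $S$ and each injection
$\iota\colon T\to S$ it specifies a node $o|\iota$ on $T$, such that
$o|\mathrm{id}=o$ and $(o|\iota)|\kappa=o|(\iota\circ\kappa)$. It is \emph{rigid}
if the identity is the only permutation $\iota$ with $o|\iota=o$. A family $(A_o)$
of objects on the variable sets of the nodes is \emph{natural} if
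$A_{o|\iota}=A_o|\iota$ always holds.
\end{definition}

A natural family is determined by its values at the finitely many nodes on the
sets $[n]$, $n\le k$. For a finite set $V$, the injections into $V$ from sets of
size at most $k$ form a rigid $k$-complex $\cN_V$. Its natural families are the
families $(A_S)_{S\subseteq V,\,|S|\le k}$ with $A_S|T=A_T$ for $T\subseteq S$.

Fix a rigid $k$-complex and a natural family of frames $(\Phi_o)$. An
\emph{oriented edge} is a triple $(o,X,Y)$ such that $\{X,Y\}$ is an edge of
$\Phi_o$.

\begin{definition}
Let $o$ and $o'$ be nodes on $S$ and $S'$. A \emph{link} from $(o,X,Y)$ to
$(o',X',Y')$ consists of a frame $\Theta$ on a finite set $V$, injections
$i\colon S\to V$ and $j\colon S'\to V$, and a face $G$ of $\Theta$, such that
\begin{enumerate}
\item $\Theta|i=\Phi_o$ and $\Theta|j=\Phi_{o'}$;
\item $\{(Z|i,Z|j):Z\in G\}=\{(X,X'),(Y,Y')\}$;
\item the \emph{overlap} $h=j^{-1}\circ i$, a partial injection from $S$ to $S'$,
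satisfies $o|\operatorname{dom}h=o'|h$.
\end{enumerate}
We write $e\approx e'$ if there is a link from $e$ to $e'$.
\end{definition}

Links can be reversed. They can also be composed: glue the two variable sets along
the middle node, keeping them otherwise disjoint, and apply
Lemma~\ref{lem:basic}(4). The overlap of the composite is the composite of the
overlaps. Hence $\approx$ is an equivalence relation. If $e=(o,X,Y)$ and
$X|\iota\ne Y|\iota$, then $e|\iota=(o|\iota,X|\iota,Y|\iota)$ is an oriented
edge, and the face $\{X,Y\}$ shows that $e\approx e|\iota$.

Any link can be restricted to $i(S)\cup j(S')$. If $o=o'$ and the overlap is the
identity on $C\subseteq S$, then the restricted frame is a subset of
$\Phi_o^{(2)}$, formed over $C$, with both projections $\Phi_o$. By mixing, all
large powers of such a link, when they are defined, restrict to links with frame
$\Phi_o^{(2)}$.

\begin{lemma}\label{lem:orient}
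No oriented edge satisfies $(o,X,Y)\approx(o,Y,X)$.
\end{lemma}

\begin{proof}
A link from $(o,X,Y)$ to $(o,Y,X)$ is also a link from $(o,Y,X)$ to $(o,X,Y)$. So
its odd powers are again links from $(o,X,Y)$ to $(o,Y,X)$. Let $h$ be its overlap
and $C$ the union of the cycles of $h$. The permutation that $h$ induces on $C$
fixes the node $o|C$, so it is the identity. All other points eventually leave the
domain of $h$. Thus a large odd power of the link has overlap $\mathrm{id}_C$, and
a further odd power has frame $\Phi_o^{(2)}$. Its face is a swap, contrary to
Theorem~\ref{thm:swap}.
\end{proof}

\begin{proposition}\label{prop:choice}
For every natural family of flat faces $F_o\subseteq K(\Phi_o)$ there is a natural
family of atoms $X_o\in F_o$.
\end{proposition}

\begin{proof}
Suppose that not all $F_o$ are singletons. It suffices to find a smaller natural
family of faces. We construct functions $\lambda_o$ on $F_o$, not all constant,
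that extend to $\cE(\Phi_o)$ and have the following property.
\begin{itemize}
\item[$(*)$] If $\{X,Y\}\subseteq F_o$ is an edge and $X|\iota\ne Y|\iota$, then
$\lambda_o(X)-\lambda_o(Y)$ and
$\lambda_{o|\iota}(X|\iota)-\lambda_{o|\iota}(Y|\iota)$ have the same sign.
\end{itemize}

Given such functions, let $F'_o$ be the face of minimisers of $\lambda_o$ in
$F_o$. We check that this family is natural. Let $X\in F'_o$. If
$X|\iota\notin F'_{o|\iota}$, apply Lemma~\ref{lem:descent} to the pullback of
$\lambda_{o|\iota}$. By $(*)$, the resulting edge also decreases $\lambda_o$,
which is impossible. Conversely, let $X'\in F'_{o|\iota}$, and let $X$ minimise
$\lambda_o$ among the atoms of $F_o$ that restrict to $X'$. If $X\notin F'_o$,
some edge $\{X,Y\}\subseteq F_o$ decreases $\lambda_o$. Then $Y|\iota\ne X'$, and
$(*)$ contradicts $X'\in F'_{o|\iota}$.

Let $n$ be the least size of the variable set of a node $o$ with $|F_o|>1$. Call
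an oriented edge \emph{mobile} if it has a link to itself whose overlap is the
identity on a set of fewer than $n$ variables. Conjugating this link shows that
mobility is invariant under $\approx$.

\medskip\noindent\emph{Case 1: some $F_o$ contains a mobile oriented edge.}
Let $\cO$ be the $\approx$-class of this edge. Consider any $e=(o,X,Y)\in\cO$ with
$X,Y\in F_o$. It has a link to itself with overlap $\mathrm{id}_C$, where $|C|<n$,
and with frame $\Phi_o^{(2)}$. Let $f$ be a penalty for the face of this link.

The face $F_o|C$ is a singleton. So any $Z,Z'\in F_o$ are the two restrictions of
some atom of $\Phi_o^{(2)}$. Let $\bar f(Z,Z')$ be the least value of $f$ on such
an atom, and put
\[
\lambda_e(Z)=\bar f(Z,X)-\bar f(Z,Y)\qquad(Z\in F_o).
\]
Both terms extend to $\cE(\Phi_o)$ by Lemma~\ref{lem:basic}, and so does
$\lambda_e$ by flatness. We have $\lambda_e(X)<0<\lambda_e(Y)$.

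Suppose that $\{Z,Z'\}\subseteq F_o$ is an edge with
$\lambda_e(Z)<\lambda_e(Z')$, that is,
\[
2\gamma:=\bar f(Z',X)+\bar f(Z,Y)-\bar f(Z,X)-\bar f(Z',Y)>0 .
\]
On $\{Z,Z'\}\times\{X,Y\}$, add to $\bar f$ the constant
$\bar f(Z,X)+\gamma-\bar f(Z',X)$ when the first argument is $Z'$, and the
constant $\bar f(Z,X)+\gamma-\bar f(Z,Y)$ when the second is $Y$. The result is
minimal exactly at $(Z,X)$ and $(Z',Y)$. The added functions live on edges, so
they extend to $\cE(\Phi_o)$. Minimising their sum with $f$ over the face of atoms
above $\{Z,Z'\}\times\{X,Y\}$ therefore gives a link from $(o,Z,Z')$ to $e$. Thus
$(o,Z,Z')\in\cO$.

Let $\lambda_o$ be the sum of $\lambda_e$ over all $e\in\cO$ that lie in $F_o$. By
Lemma~\ref{lem:orient}, $\cO$ contains at most one orientation of each edge. So an
edge $\{Z,Z'\}\subseteq F_o$ satisfies $\lambda_o(Z)<\lambda_o(Z')$ if and only if
$(o,Z,Z')\in\cO$. Since $e\approx e|\iota$, property $(*)$ follows.

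\medskip\noindent\emph{Case 2: no $F_o$ contains a mobile oriented edge.}
For nodes $o$ on $n$ variables, choose functions $\lambda_o$ on $F_o$ that extend
to $\cE(\Phi_o)$, are not all constant, and are compatible with bijections between
variable sets. This is possible by rigidity: choose a penalty for an atom of $F_o$
at one node in each isomorphism class, and transport it. For a node $o$ on an
arbitrary set $S$, put
\[
\lambda_o(X)=\sum_{T\subseteq S,\ |T|=n}\lambda_{o|T}(X|T).
\]
Let $e=(o,X,Y)$ be an oriented edge in $F_o$. Suppose that $X$ and $Y$ differ on
$S'\subseteq S$ and on an $n$-element set $T\subseteq S$. The face $\{X,Y\}$ links
$e|T$ to $e|S'$ with overlap $\mathrm{id}_{T\cap S'}$. Composing this link with
its reverse shows that $e|T$ is mobile unless $T\subseteq S'$. So every set $T$
that contributes to $\lambda_o(X)-\lambda_o(Y)$ is contained in $S'$, and the two
differences in $(*)$ are equal.
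\end{proof}

\section{Tractability via Rounding}\label{sec:round}

We use the word \emph{cells} for one of two systems of subsets of the sets $B^S$:
the orbits of $\Aut(\Gamma)$, or, if $\Gamma$ is finite-valued, the atoms. In both
systems, restrictions of cells are cells, functions in $\cE(S)$ are constant on
cells, and every tuple that lies in an atom of a frame lies in a cell.

Let $\phi$ be an instance with variable set $V$, and let $k$ be at least the
maximal arity in $\tau$. The relaxation $\LP_k(\phi)$ is of Sherali--Adams type.
It asks for a distribution $p_S$ on the cells in $B^S$, for each $S\subseteq V$
with $|S|\le k$, such that $p_S|T=p_T$ for $T\subseteq S$. It minimises the sum of
$p_S(R(\bar x))$ over the summands $R(\bar x)$ of $\phi$, where $S$ is the set of
variables in $\bar x$. For fixed $\Gamma$ and $k$ this is a linear program of
polynomial size, in which infinite costs force some probabilities to be zero. Its
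optimum is at most the cost of $\phi$, because a satisfiable instance has an
optimal solution in a cell.

\begin{definition}
The cells \emph{have samplers} if for every $k$ there are distributions $\nu_X$ on
$X$, for all cells $X\subseteq B^S$ with $|S|\le k$, such that
$\nu_X|\iota=\nu_{X|\iota}$ for all injections $\iota$ into $S$.
\end{definition}

For distributions on $B^S$, write $q\le p$ if $q(f)\le p(f)$ for all
$f\in\cE(S)$. Let $\Phi(p)$ be the smallest frame that contains the support of
$p$. Then $\Phi(p|\iota)=\Phi(p)|\iota$. Moreover, $q\le p$ holds if and only if
$q$ is supported in $\Phi(p)$ and $q\preceq p$ in that frame.

\begin{lemma}\label{lem:flatten}
Suppose that the cells have samplers. For every natural family $(p_o)$ of
distributions on cells, there is a natural family $(q_o)$ of distributions on
cells such that $q_o\le p_o$ and $q_o$ is reduced in $\Phi(q_o)$ for all $o$.
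\end{lemma}

\begin{proof}
Among the natural families below $(p_o)$, choose one whose family of frames
$(\Phi_o)$ is minimal under inclusion. All natural families below it have the same
frames, and they form a compact set. Choose $(q_o)$ in this set so as to minimise
$\sum_o q_o(h_{\Phi_o})$, summed over the nodes on the sets $[n]$, $n\le k$. Then
every natural family $(q'_o)$ below $(q_o)$ satisfies $q'_o\equiv q_o$ in $\Phi_o$
for all $o$.

Let $t$ bound the number of cells on at most $k$ variables. Let $W\subseteq B$ be
a finite set that contains all entries of tuples in the supports of the samplers.
Put $V=W^t\times[k]$, and let $z_1,\dots,z_t\in B^V$ be the first $t$ coordinate
projections. Let $\bar p$ be the average of the point masses at $z_1,\dots,z_t$.
By Lemma~\ref{lem:reduced}(1), there is a distribution $\bar q\le\bar p$ on atoms
of $\Phi(\bar p)$ that is reduced in $\Phi(\bar p)$.

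For a node $o$ on $S$, draw cells $X_1,\dots,X_t$ from $q_o$, then tuples $a_j$
from $\nu_{X_j}$, and a uniformly random injection $\alpha\colon S\to[k]$, all
independently. They define a random injection
$\omega=(a_1,\dots,a_t,\alpha)\colon S\to V$. Let $q'_o$ be the average over
$\omega$ of the distribution that $\bar q|\omega$ induces on cells. The law of
$\omega\circ\iota$ is the law of the injection drawn for $o|\iota$, so $(q'_o)$ is
natural.

For each $\omega$ we have $\bar q|\omega\le\bar p|\omega$, and $\bar p|\omega$ is
the empirical distribution of $a_1,\dots,a_t$. Averaging gives $q'_o\le q_o$.
Hence $q'_o\equiv q_o$, which forces $\bar q|\omega\equiv\bar p|\omega$ in
$\Phi_o$ for every possible $\omega$. Take $\omega$ such that $X_1,\dots,X_t$
exhaust the support of $q_o$. Then $\Phi(\bar p)|\omega=\Phi_o$, so
$\bar q|\omega$ is reduced in $\Phi_o$ by Lemma~\ref{lem:reduced}(3). Therefore
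$\bar p|\omega$ is reduced. It has the same cells in its support as $q_o$, so
$q_o$ is reduced too.
\end{proof}

\begin{theorem}[rounding]\label{thm:round}
Suppose that $\Gamma$ is mixing and does not pp-construct $\OIT$, and that the
cells have samplers. Let $(p_o)$ be a natural family of distributions on cells
over a rigid $k$-complex. Then there are a natural family of frames $(\Phi_o)$ and
a random natural family of atoms $X_o\in K(\Phi_o)$ with the following property.
If $o$ is a node on $S$ and $f\in\cE(S)$ satisfies $p_o(f)<\infty$, then $f$ is
finite on $\Phi_o$ and
\[
\mathbb E\,f(X_o)\le p_o(f).
\]
\end{theorem}

\begin{proof}
Take $(q_o)$ from Lemma~\ref{lem:flatten} and put $\Phi_o=\Phi(q_o)$. Consider the
families $(r_o)$ such that $r_o$ is a distribution supported in $F(q_o)$ and
$r_o|\iota\equiv r_{o|\iota}$ for all $o$ and $\iota$. Up to $\equiv$, they form a
compact convex set $P$ of finite dimension, which contains $(q_o)$. By Minkowski's
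theorem, it suffices to show that every extreme point of $P$ is given by a natural
family of atoms.

Let $(r_o)$ be extreme. By Lemma~\ref{lem:reduced}, each $r_o$ is reduced, and the
faces $F(r_o)\subseteq F(q_o)$ are flat and form a natural family. We may assume
that $r_o$ has support $F(r_o)$. Proposition~\ref{prop:choice} gives a natural
family of atoms $X_o\in F(r_o)$. For small $\eta>0$, both $(\delta_{X_o})$ and
$((1+\eta)r_o-\eta\delta_{X_o})$ lie in $P$, and $(r_o)$ is a proper convex
combination of them. Hence $r_o\equiv\delta_{X_o}$ for all $o$.
\end{proof}

\section{Finite-Valued Structures}\label{sec:fv}

In this section $\Gamma$ is finite-valued and the cells are the atoms. Two things
remain to be shown: that locally consistent atoms come from a global assignment,
and that samplers exist. Both follow from the absence of a pp-construction.

\begin{proposition}\label{prop:helly}
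Suppose that $\Gamma$ does not pp-construct $\OIT$. Let $X_1,\dots,X_t$ be atoms
on sets $S_1,\dots,S_t\subseteq V$, any two of which agree on the intersection of
their variable sets. Then some atom on $V$ restricts to all of them.
\end{proposition}

\begin{proof}
We use induction on $t$. For $t\le2$ apply Lemma~\ref{lem:basic}(3) and~(4). For
$t\ge3$, let $F$ be the face of atoms on $V$ that restrict to $X_4,\dots,X_t$, and
put $F_i=\{Z\in F:Z|S_i=X_i\}$ for $i\in[3]$. By induction, any two of the $F_i$
intersect. Suppose that $F_1\cap F_2\cap F_3=\emptyset$. We call any choice of a
face $F$ and atoms $X_1,X_2,X_3$ with these two properties \emph{critical}.

We first arrange that $F|S_1$ is an edge. The face $A'=(F_2|S_1)\cap(F_3|S_1)$
contains $X_1$. Its non-empty subset $A=(F_2\cap F_3)|S_1$ does not.
Lemma~\ref{lem:descent}, applied repeatedly to a penalty for $X_1$, gives a path
of edges in $A'$ from $A$ to $X_1$. So there is an edge $\{Y,X\}\subseteq A'$ with
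$Y\in A$ and $X\notin A$. Replace $X_1$ by $X$, and $F$ by the preimage of
$\{X,Y\}$ in $F$. The new choice is critical.

Do the same for $S_2$ and $S_3$. In a critical choice every $F|S_i$ has at least
two elements, so we end with edges $F|S_i=\{X_i,Y_i\}$ for all $i\in[3]$. The
restrictions of the atoms of $F_3$ to $S_1$ and $S_2$ include the pairs
$(X_1,Y_2)$ and $(Y_1,X_2)$, but not $(X_1,X_2)$. Minimise on $F_3$ the number of
$i\in\{1,2\}$ with $Z|S_i=Y_i$. The resulting face is a link from $(S_1,X_1,Y_1)$
to $(S_2,Y_2,X_2)$ in the complex $\cN_V$ with $k=|V|$. Using $F_1$ and $F_2$ in
the same way, we obtain
\[
(S_1,X_1,Y_1)\approx(S_2,Y_2,X_2)\approx(S_3,X_3,Y_3)\approx(S_1,Y_1,X_1).
\]
This contradicts Lemma~\ref{lem:orient}.
\end{proof}

\begin{lemma}\label{lem:share}
If $\Gamma$ does not pp-construct $\OIT$, then the atoms have samplers.
\end{lemma}

\begin{proof}
Fix $k$. For a large $M$, choose injections $\kappa_J\colon K(B^J)\to\Z_M$ for all
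$J\subseteq[k]$. Let $W$ be the set of pairs $(i,\xi)$, where $i\in[k]$ and $\xi$
maps the subsets of $[k]$ to $\Z_M$.

For an atom $X$ on $S$ with $|S|\le k$, define a random injection
$\omega_X\colon S\to W$ by $\omega_X(x)=(\alpha(x),\xi_x)$. Here
$\alpha\colon S\to[k]$ is a uniformly random injection, and the values $\xi_x(J)$
are uniformly random subject to
\[
\sum_{x\in\alpha^{-1}(J)}\xi_x(J)=\kappa_J\bigl(X|\alpha^{-1}_J\bigr)
\qquad\text{for all non-empty }J\subseteq\alpha(S),
\]
where $\alpha^{-1}_J\colon J\to S$ is the restriction of $\alpha^{-1}$. Different
equations involve different unknowns, and any proper subset of the unknowns in one
equation is uniformly distributed. Hence $\omega_X\circ\iota$ has the same law as
$\omega_{X|\iota}$.

Each possible value $\omega$ of $\omega_X$ transports $X$ to an atom on
$\omega(S)\subseteq W$. By the equations, the restriction of this atom to a subset
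of $\omega(S)$ is determined by the elements of that subset. So any two atoms
obtained in this way agree on their common variables. By
Proposition~\ref{prop:helly}, there is $z\in B^W$ such that $z\circ\omega\in X$
for all $X$ and all possible values $\omega$ of $\omega_X$. Let $\nu_X$ be the law
of $z\circ\omega_X$.
\end{proof}

\begin{theorem}\label{thm:fv}
Let $\Gamma$ be a finite-valued structure with an oligomorphic automorphism group
and a finite signature of maximal arity $r$. If $\Gamma$ pp-constructs $\OIT$,
then $\VCSP(\Gamma)$ is NP-hard. Otherwise the optimum of $\LP_r(\phi)$, formed
over atoms, equals the cost of $\phi$ for every instance $\phi$, and
$\VCSP(\Gamma)$ is in P.
\end{theorem}

\begin{proof}
The first case is known (Section~\ref{sec:prelim}). In the second case, an optimal
solution of $\LP_r(\phi)$ is a natural family over $\cN_V$, where $V$ is the
variable set of $\phi$. By Lemma~\ref{lem:share}, Theorem~\ref{thm:round} applies.
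Some outcome $(X_S)$ has total cost at most the optimum of the linear program. By
Proposition~\ref{prop:helly}, one assignment realises all the atoms $X_S$.
\end{proof}

\begin{remark}
The dichotomy fails if infinite costs are allowed. Unless $\mathrm P=\mathrm{NP}$,
there are relational structures with an oligomorphic automorphism group whose CSP
is in coNP, but neither in P nor coNP-complete~\cite{BG}. Such a CSP is not
NP-hard either.
\end{remark}

\section{Application: Resilience}\label{sec:res}

Let $\tau$ be a finite signature of relations of positive arity. A
\emph{conjunctive query} is a primitive positive $\tau$-sentence. We assume that
it has no equalities and that each variable occurs in a conjunct. Its
\emph{canonical database} has the variables as elements and the conjuncts as
facts, and the query is \emph{connected} if this structure is. The
\emph{resilience problem} for a query $\mu$ and a set $\sigma\subseteq\tau$ of
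exogenous relations is the following. Given a finite $\tau$-structure whose facts
have multiplicities, and a number $u$, decide whether $\mu$ can be made false by
deleting facts outside $\sigma$ of total multiplicity at most $u$.

For a $\tau$-structure $\bB$, let $\CSP(\bB)$ be the class of finite structures
with a homomorphism to $\bB$. In the valued structure $\Gamma(\bB,\sigma)$, a
relation $R$ costs $0$ on $R^\bB$. Elsewhere it costs $1$ if $R\notin\sigma$, and
$\infty$ if $R\in\sigma$. The structure $\bB$ is a \emph{dual} of $\mu$ if
$\CSP(\bB)$ is the class of finite structures that violate $\mu$. In that case the
resilience of a database is the cost in $\Gamma(\bB,\sigma)$ of the sum of its
facts~\cite[Section~8]{BSL}.

\subsection{Duals}

Until Section~\ref{sec:conn}, $\mu$ is a union of connected conjunctive queries.
Let $m\ge2$ bound the arities in $\tau$ and the number of variables in each
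disjunct. For a $\tau$-structure $\bD$, let $\bD^+$ be its expansion by all
relations defined by connected equality-free primitive positive formulas with at
most $m$ variables, at least one of them free. We fix a finite list of such
formulas and call them \emph{small}. Let $s$ exceed the number of conjuncts in
every small formula and in every disjunct of $\mu$.

\begin{theorem}[{\cite{CSS,HN}; see~\cite[Section~8.4]{BSL}}]\label{thm:css}
There is a countable dual $\bB=\bB_\mu$ of $\mu$ such that $\bB^+$ is homogeneous
and finitely bounded. The age of $\bB^+$ consists of the structures that embed
into $\bD^+$ for some finite $\bD$ that violates $\mu$.
\end{theorem}

Let $\Gamma=\Gamma_{\mu,\sigma}=\Gamma(\bB,\sigma)$. Then
$\Aut(\Gamma)=\Aut(\bB^+)$ is oligomorphic. From now on, the cells are the orbits.

\begin{lemma}\label{lem:mixing}
$\Gamma$ is mixing.
\end{lemma}

\begin{proof}
Let $\Theta\subseteq\Psi^{(2)}$ be a frame with both projections $\Psi$. It is
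defined in $\bB$ by an equality-free primitive positive formula $\varphi$. Let
$n\ge s$ and $(c,u,v)\in\Psi^{(2)}$. Take a finite substructure $\bD_0$ of $\bB$
that contains the entries of $(c,u,v)$ and witnesses for all small formulas that
hold on these entries. Form $\bD$ by adding to $\bD_0$ the canonical databases of
\[
\varphi(c,u_0,u_1),\ \dots,\ \varphi(c,u_{n-1},u_n),
\]
where $u_0=u$, $u_n=v$, and all other variables become new elements.

If the facts added for one of these $n$ formulas are omitted, the rest has a
homomorphism to $\bB$ that fixes $\bD_0$. Indeed, since both projections of
$\Theta$ are $\Psi$, we can extend forwards from $u$ and backwards from $v$. A
match of a small formula or of a disjunct of $\mu$ uses fewer than $n$ facts.
Therefore $\bD$ violates $\mu$, and $\bD^+$ and $\bB^+$ agree on the entries of
$(c,u,v)$. By Theorem~\ref{thm:css} and homogeneity, $\bD$ has an embedding into
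$\bB$ that fixes these entries. Hence $(c,u,v)\in\Theta^n$.
\end{proof}

Samplers come from the following theorem. For a set $\mathcal F$ of structures,
\emph{$\mathcal F$-free} means that no member of $\mathcal F$ has a homomorphism
to the structure.

\begin{theorem}[{Herwig and Lascar~\cite[Theorem~3.2]{HL}}]\label{thm:hl}
Let $\mathcal F$ be a finite set of finite structures in a finite relational
signature. Let $\bA$ be a finite substructure of an $\mathcal F$-free structure
$\bM$, and suppose that every isomorphism between substructures of $\bA$ extends
to an automorphism of $\bM$. Then there is also a finite $\mathcal F$-free
structure $\bM$ with these properties.
\end{theorem}

\begin{lemma}\label{lem:eppa}
The orbits of $\Aut(\Gamma)$ have samplers.
\end{lemma}

\begin{proof}
Let $\bM$ be the expansion of $\bB^+$ by the complement $N_\eta$ of each small
formula $\eta$. It is homogeneous. Let $\mathcal F$ consist of the canonical
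databases of the disjuncts of $\mu$ and of the formulas
$\eta(\bar x)\wedge N_\eta(\bar x)$. Then $\bM$ is $\mathcal F$-free. Fix $k$, and
let $A_0\subseteq B$ be a finite set that contains a representative of every orbit
of tuples of length at most $k$. Let $\bA$ be a finite substructure of $\bM$ that
contains $A_0$ and witnesses for all small formulas that hold on $A_0$.

Let $\bD$ be the $\tau$-reduct of the finite structure given by
Theorem~\ref{thm:hl}. It violates $\mu$. Moreover, $\bD^+$ and $\bB^+$ agree on
$A_0$: true formulas have witnesses in $\bA$, and false ones stay false because of
the relations $N_\eta$. Let $e$ be an embedding of $\bD^+$ into $\bB^+$.

For an orbit $X\subseteq B^S$ with $|S|\le k$, choose $a\in X\cap A_0^S$. Let
$\nu_X$ be the law of $e\circ\gamma\circ a$ for a uniformly random
$\gamma\in\Aut(\bD)$. By homogeneity of $\bB^+$, this is a distribution on $X$.
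Any two choices of $a$ are related by an isomorphism between substructures of
$\bA$, which extends to an automorphism of $\bD$. So $\nu_X$ does not depend on
$a$, and $\nu_X|\iota=\nu_{X|\iota}$ follows.
\end{proof}

\subsection{The Resilience Tractability Conjecture}

We first construct the homogeneous structure required by the conjecture. It
expands $\bB^+$ by relations that break symmetries such as the one in
Example~\ref{ex:oriented}.

Membership in $\Age(\bB^+)$ can be tested as follows. Given a finite structure,
replace each fact by the canonical database of the formula that defines it, and
call the result $\bD$. The structure lies in the age if and only if $\bD$ violates
$\mu$ and $\bD^+$ induces the given structure. This holds because $\bD$ maps
homomorphically to any witness for membership, fixing the given elements. A
failure of the test involves at most $k:=ms$ of these elements. So a finite
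structure lies in the age whenever its substructures of size at most $k$ do.

Call a $\tau$-structure $\bF$ \emph{full} if all its relations contain all tuples.
A small formula holds in a direct product if and only if it holds in every factor,
and it always holds in a full factor. Multiplying an amalgam by a full structure
thus shows that $\Age(\bB^+)$ has strong amalgamation.

Expand the members of $\Age(\bB^+)$ in all possible ways by relations
$L_2,\dots,L_k$, where $L_n$ consists of exactly one enumeration of each
$n$-element set. These expansions form an amalgamation class. Its Fra\"iss\'e
limit $\bC$ is a generic superposition~\cite[Section~2.3]{Book}, so we may take it
to be an expansion of $\bB^+$. It is homogeneous and finitely bounded, and its age
is again determined by substructures of size at most $k$.

Fix a prime $\ell>k$. Let $G$ be the permutation group on $B^\ell$ generated by
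$\Aut(\bC)^\ell$ and the cyclic shift. Let $\cN$ be the $k$-complex whose nodes on
$S$ are the $G$-orbits of injections $a=(a_1,\dots,a_\ell)\colon S\to B^\ell$. For
the node $o$ of $a$, let $p_o$ be the average of the point masses at the
$\Aut(\Gamma)$-orbits of $a_1,\dots,a_\ell$. The family $(p_o)$ is natural.

\begin{lemma}\label{lem:rigid}
The complex $\cN$ is rigid.
\end{lemma}

\begin{proof}
Suppose that a permutation $\iota$ of $S$ fixes the node of $a$. Let $t_j$ be the
$\Aut(\bC)$-orbit of $a_j$, with $j\in\Z_\ell$. There is $i\in\Z_\ell$ with
$t_j|\iota=t_{j+i}$ for all $j$. If $n$ is the order of $\iota$, then
$t_j=t_{j+ni}$ for all $j$. Since $\ell>|S|$ is prime, $n$ is invertible modulo
$\ell$, so $t_j=t_{j+i}$. Thus $a_j\circ\iota=\gamma_j\circ a_j$ for some
$\gamma_j\in\Aut(\bC)$. The automorphism $\gamma_j$ preserves the set $a_j(S)$, so
it fixes this set pointwise because of the relations $L_2,\dots,L_k$. Hence
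$a\circ\iota=a$, and $\iota$ is the identity.
\end{proof}

A \emph{behaviour} is a natural family $\beta=(\beta_o)$ over $\cN$, where for a
node $o$ on $S$ the structure $\beta_o\in\Age(\bC)$ has domain $S$. There are
finitely many behaviours. Define the cost of $R(\bar x)$ in $\beta_o$ as in
$\Gamma(\beta_o,\sigma)$, and consider the following condition.
\begin{itemize}
\item[(C)] There is a distribution on behaviours such that for every node $o$ on
$S$, every $R\in\tau$, and every tuple $\bar x$ over $S$, the expected cost of
$R(\bar x)$ in $\beta_o$ is at most $p_o(R(\bar x))$.
\end{itemize}

\begin{lemma}\label{lem:C}
Condition {\rm(C)} is decidable from $\mu$ and $\sigma$. If it holds, then
$\Gamma$ has a fractional polymorphism of arity $\ell$ that is canonical and
pseudo cyclic with respect to $\Aut(\bC)$.
\end{lemma}

\begin{proof}
An orbit of $\Aut(\bC)$ on $B^S$ is described by a member of $\Age(\bC)$ and a
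surjection from $S$ onto it, and membership in $\Age(\bC)$ is decidable. So the
nodes, the behaviours, and the numbers $p_o(R(\bar x))$ can be computed. Then (C)
is the feasibility of a finite linear program.

A behaviour $\beta$ defines a structure on $B^\ell$: on each set
$S\subseteq B^\ell$ of size at most $k$, put the structure $\beta_o$, where $o$ is
the node of the inclusion of $S$. This is consistent by naturality, and $G$ acts
on the result by automorphisms. All its finite substructures lie in $\Age(\bC)$,
so it has an embedding $f_\beta\colon B^\ell\to B$ into $\bC$. By homogeneity,
$f_\beta$ maps tuples in the same $G$-orbit to the same $\Aut(\bC)$-orbit. Hence
$f_\beta$ is canonical and pseudo cyclic.

Let $R$ have arity $n$ and let $a^1,\dots,a^\ell\in B^n$. Put
$x_i=(a^1_i,\dots,a^\ell_i)$, and let $o$ be the node of the inclusion of
$\{x_1,\dots,x_n\}$. Then $R(f_\beta(a^1,\dots,a^\ell))$ is the cost of
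$R(\bar x)$ in $\beta_o$, and $p_o(R(\bar x))$ is the average of the values
$R(a^j)$. So the distribution in (C) gives a fractional polymorphism.
\end{proof}

Item (2) of the next theorem is the conjecture of~\cite[Section~8.5]{BSL}, with
$\bB_\mu$ itself as the dual.

\begin{theorem}\label{thm:main}
Let $\mu$ be a union of connected conjunctive queries and let
$\sigma\subseteq\tau$. Suppose that $\Gamma_{\mu,\sigma}$ does not pp-construct
$\OIT$. Then:
\begin{enumerate}
\item the resilience of every bag database equals the optimum of $\LP_m$, formed
over orbits, for the sum of its facts;
\item condition {\rm(C)} holds, and $\Gamma_{\mu,\sigma}$ has a fractional
polymorphism of arity $\ell\ge2$ that is canonical and pseudo cyclic with respect
to the automorphism group of the finitely bounded homogeneous expansion $\bC$ of
$\bB_\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:mixing} and~\ref{lem:eppa}, Theorem~\ref{thm:round} applies to
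$\Gamma$.

(1) We may assume that the linear program has a finite optimum. Round an optimal
solution over the $m$-complex $\cN_V$, where $V$ is the domain of the database.
Take an outcome $(X_S)$ whose total cost is at most the optimum. Delete every fact
that has non-zero cost on the atom of its variable set. Exogenous facts have
finite cost, so they are kept, and the deleted multiplicity is the total cost. If
$|S|\le m$, then any tuple in $X_S$ is a homomorphism to $\bB$ from the remaining
facts on $S$. Each disjunct of $\mu$ has at most $m$ variables, so the remaining
database violates $\mu$.

(2) By Lemma~\ref{lem:rigid}, we can round the family $(p_o)$ over $\cN$. We turn
each outcome $(X_o)$ into a behaviour. Let $o$ be a node on $S$. Declare that a
relation of $\bB^+$ holds for $\bar x$ in $\beta_o$ if it holds for $b(\bar x)$
for all $b\in X_o$. This is natural, because $X_{o|\iota}=X_o|\iota$.

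Let $b_1,\dots,b_t$ represent the orbits in $X_o$, and let $\bF$ be the full
structure on $S$. Then $x\mapsto(b_1(x),\dots,b_t(x),x)$ embeds the structure just
defined into $(\bB^t\times\bF)^+$. The product violates $\mu$, and we may pass to
a finite substructure that contains the necessary witnesses. So our structure lies
in $\Age(\bB^+)$.

To define $L_n$, choose one node on $[n]$ in each isomorphism class. Put an
injective tuple $\bar x\colon[n]\to S$ into $L_n$ if $o|\bar x$ is a chosen node.
This is natural, and by rigidity it selects exactly one enumeration of each
$n$-element set. Thus $\beta$ is a behaviour.

If $p_o(R(\bar x))$ is finite, then $R(\bar x)$ is constant on $X_o$, and its value
there is its cost in $\beta_o$. So Theorem~\ref{thm:round} gives (C), and
Lemma~\ref{lem:C} completes the proof.
\end{proof}

\subsection{Disconnected and Recursive Queries}\label{sec:conn}

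Connectivity is removed by a padding argument like that
of~\cite[Section~8.1]{BSL}. We state it in the form that we need.

\begin{lemma}\label{lem:union}
Suppose that the finite structures that violate a query $\mu$ form the class
$\CSP(\bB_1)\cup\dots\cup\CSP(\bB_t)$, where no $\CSP(\bB_i)$ contains another.
The resilience problem for $\mu$ and $\sigma$ is in P if every
$\VCSP(\Gamma(\bB_i,\sigma))$ is in P, and it is NP-hard if one of them is.
\end{lemma}

\begin{proof}
The resilience of a database is the minimum of its costs in the structures
$\Gamma(\bB_i,\sigma)$, which gives the first claim. For the second, fix $i$ and
choose $\bD_j\in\CSP(\bB_i)\setminus\CSP(\bB_j)$ for each $j\ne i$. Consider a
database and a threshold $u$, which we may assume to be at most the total
multiplicity. Add disjoint copies of all $\bD_j$, giving each new fact
multiplicity $u+1$. The cost in $\Gamma(\bB_i,\sigma)$ is unchanged, and all other
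costs now exceed $u$.
\end{proof}

\begin{theorem}\label{thm:ucq}
For every union $\mu$ of conjunctive queries and every $\sigma\subseteq\tau$, the
resilience problem under bag semantics is in P or NP-complete. There is an
algorithm that, given $\mu$ and $\sigma$, outputs a correct one of these two
statements.
\end{theorem}

\begin{proof}
The problem is in NP. Split the disjuncts of $\mu$ into connected components and
use distributivity to write $\mu$ as $\mu_1\wedge\dots\wedge\mu_t$, where each
$\mu_i$ is a union of connected queries. Drop conjuncts until none implies
another. This can be done effectively, and Lemma~\ref{lem:union} applies to the
duals $\bB_{\mu_i}$.

Now test (C) for each $\mu_i$. If it holds for all $i$, then the problem is in P by
Lemma~\ref{lem:C} and Theorem~\ref{thm:bsl}. If it fails for some $i$, then
$\Gamma_{\mu_i,\sigma}$ pp-constructs $\OIT$ by Theorem~\ref{thm:main}, and the
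problem is NP-hard.
\end{proof}

Bodirsky, Kn\"auer, and Rudolph~\cite{BKR} proved the following. If a class of
finite structures is definable in guarded second-order logic and its complement is
closed under homomorphisms, then it is a finite union of classes $\CSP(\bB_i)$,
where each $\Aut(\bB_i)$ is oligomorphic. The structures
$\Gamma(\bB_i,\emptyset)$ are finite-valued, so Theorem~\ref{thm:fv} and
Lemma~\ref{lem:union} give our last result.

\begin{corollary}\label{cor:gso}
Let $\mu$ be a sentence of guarded second-order logic whose finite models are
closed under homomorphisms. Then the resilience problem for $\mu$ under bag
semantics, without exogenous relations, is in P or NP-hard.
\end{corollary}

The corollary applies to unions of conjunctive two-way regular path queries and to
monadic and guarded Datalog programs (see~\cite{BKR}). These queries can be
evaluated in polynomial time, so their resilience problems are in P or
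NP-complete.

\section{Conclusion and Future Work}\label{sec:concl}

We have classified resilience under bag semantics for all unions of conjunctive
queries, and the VCSPs of all finite-valued structures with an oligomorphic
automorphism group. Unless $\mathrm P=\mathrm{NP}$, a pp-construction of
$(\{0,1\};\OIT)$ is the only source of hardness for these templates.

Our tractability results carry over to set semantics, but the hardness proof does
not, since it scales penalties by large constants. The two semantics are known to
differ in complexity for some queries~\cite{MG}.

\begin{question}
Is resilience under set semantics in P or NP-complete for every union of
conjunctive queries?
\end{question}

We also do not prove the VCSP conjecture of~\cite[Section~9]{BSL} for arbitrary
structures with infinite costs. That statement contains the infinite-domain
tractability conjecture for CSPs~\cite{BPP}, and our argument needs mixing, which
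fails already for linear equations over a finite field.

Finally, condition (C) is decidable but very large, and we do not know whether the
meta-problem is decidable for the recursive queries of Corollary~\ref{cor:gso}.

\begin{question}
What is the complexity of deciding whether $\Gamma_{\mu,\sigma}$ pp-constructs
$\OIT$? Is there a syntactic description of the tractable queries?
\end{question}

\end{document}
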